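\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[a4paper, hmargin=2.8cm, vmargin={3.5cm, 3.2cm}]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\capacity}{\operatorname{cap}}
\newcommand{\PW}{\operatorname{PW}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dth}{\frac{d\theta}{2\pi}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Norms of Chebyshev polynomials on continua]
{Norms of Chebyshev polynomials on rough curves and general continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

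\begin{abstract}
We determine all continua $K$ in the plane whose Chebyshev polynomials satisfy
\[
\lim_{n\to\infty}\frac{\|T_n\|_K}{\capacity(K)^n}=1 .
\]
They are the continua whose Green function, magnified near a point that is typical for harmonic measure, looks like that of a half-plane. Every rectifiable Jordan curve is of this kind. When harmonic measure is absolutely continuous with respect to length, as it is for rectifiable arcs, we compute the limit and obtain Szeg\H{o}--Widom asymptotics. We also show that the ratio is bounded by one absolute constant for all continua, and that it is bounded for every Parreau--Widom set in the plane.
\end{abstract}
\maketitle

\section{Introduction}
\noindent Let $K\subset\bC$ be a compact set of positive logarithmic capacity. Among the monic polynomials of degree $n$ exactly one, the \emph{Chebyshev polynomial} $T_n$, has least supremum norm on $K$. Its size is measured by the \emph{Widom factor}
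\[
\calW_n(K)\coloneqq\frac{\|T_n\|_K}{\capacity(K)^n},
\]
which is at least $1$ by a theorem of Szeg\H{o} \cite{szego}. We ask for which sets
\begin{equation}\label{eq:limit}
\lim_{n\to\infty}\calW_n(K)=1 .
\end{equation}

Faber \cite{faber} obtained \eqref{eq:limit} for analytic Jordan curves, and Suetin \cite{suetin} for curves of class $C^{1,\alpha}$. The weakest hypothesis we have found in the literature is that of Mi\~na-D\'iaz, Rubin and Wennman \cite{MDRW}, who treat piecewise Dini-smooth curves with corners and cusps. For rougher sets there are upper bounds: the Widom factors are bounded for quasidisks \cite{and17,AN}, and they are $O(\log n)$ for every continuum \cite{and16}. By a continuum we mean a compact connected set with more than one point.

The limit \eqref{eq:limit} cannot hold for all Jordan curves. If $0<|c|<1/4$, the Julia set $J$ of $z^2+c$ is a quasicircle of capacity $1$. By symmetry $T_{2n}(z)=T_n(z^2+c)$, as is well known \cite{KB}. Hence $\calW_{2^k}(J)=\calW_1(J)$ for all $k$, and this number exceeds $1$ because $J$ is not a circle.

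Our main result is an exact criterion. Let $\Omega$ be the unbounded component of $\overline{\bC}\setminus K$, and let $g$ be its Green function with pole at $\infty$, extended by zero outside $\Omega$. When $K$ is a continuum, $g=\log|\phi|$ on $\Omega$, where $\phi\colon\Omega\to\{|w|>1\}$ is the conformal map with $\phi(z)/z\to1/\capacity(K)$ at $\infty$. We write $\psi=\phi^{-1}$. For $\zeta\in\Omega\setminus\{\infty\}$ we magnify $g$ around $\zeta$ by setting
\[
g_\zeta(\xi)\coloneqq\frac{g(\zeta+\xi\rho(\zeta))}{g(\zeta)},\qquad
\rho(\zeta)\coloneqq g(\zeta)\frac{\phi(\zeta)}{\phi'(\zeta)},\qquad \xi\in\bC .
\]
The scale is chosen so that $g_\zeta(\xi)=1+\Re\xi+O(|\xi|^2)$ near $0$. Put
\[
\beta_R(\zeta)\coloneqq\max_{|\xi|\le R}\bigl|g_\zeta(\xi)-(1+\Re\xi)^+\bigr| .
\]
We call $K$ \emph{flat in measure} if, for every $R>0$, the function $\theta\mapsto\beta_R(\psi(e^{y+i\theta}))$ tends to $0$ in measure on $\bT\coloneqq\bR/2\pi\mathbb{Z}$ as $y\to0+$.

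\begin{thm}\label{thm:main}
A continuum $K$ satisfies $\lim_{n\to\infty}\calW_n(K)=1$ if and only if it is flat in measure.
\end{thm}

Totik \cite{totik} showed that \eqref{eq:limit} forces $\Omega$ to be simply connected. Theorem~\ref{thm:main} therefore describes all compact sets of positive capacity that satisfy \eqref{eq:limit}. It applies, for instance, to all asymptotically conformal curves, which need not be rectifiable (Remark~\ref{rem:ac}).

Under a weak rectifiability assumption we can find the limit whether or not it equals $1$. Let $\calA$ be the set of $\theta\in\bT$ such that $\psi'$ has a finite non-zero angular limit at $e^{i\theta}$. The map $\theta\mapsto\psi(e^{i\theta})$ is at most two-to-one on $\calA$. If $\theta\neq\theta^*$ are points of $\calA$ with the same image, we set
\[
p(\theta)\coloneqq\frac{|\psi'(e^{i\theta^*})|}{|\psi'(e^{i\theta})|+|\psi'(e^{i\theta^*})|},
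\]
and for all other $\theta$ we set $p(\theta)\coloneqq1$. Thus $p(\theta)$ is the share of harmonic measure at $\psi(e^{i\theta})$ that comes from the side labelled $\theta$.

\begin{thm}\label{thm:rect}
Let $K$ be a continuum for which $\calA$ has full measure. Then
\[
\lim_{n\to\infty}\calW_n(K)=\Lambda\coloneqq\exp\Bigl(-\int_\bT\log p(\theta)\,\dth\Bigr)\in[1,2].
\]
Moreover, $\capacity(K)^{-n}\phi^{-n}T_n$ converges locally uniformly in $\Omega$ to the outer function with value $1$ at $\infty$ and boundary modulus $\Lambda p$. In particular, \eqref{eq:limit} holds for every rectifiable Jordan curve.
\end{thm}

The hypothesis is satisfied whenever $\partial\Omega$ has finite length. In general it is equivalent to the absolute continuity of harmonic measure with respect to length; see \cite[Chapters 6 and 10]{pom} and \cite[Chapter VI]{GM}. For a Jordan curve $\psi$ is injective on the circle, so $p\equiv1$, and we recover the main theorem of \cite{MDRW} without any smoothness. For smooth arcs the value $\Lambda$ was conjectured by Christiansen, Simon and Zinchenko \cite[Conjecture 3.4]{CSZrev}, correcting a prediction of Widom \cite{widom}. Buchecker, Eichinger, Rubin and Wennman \cite{BERW} recently proved the conjecture for analytic arcs, with a rate of convergence for $T_n$. Theorem~\ref{thm:rect} gives no rate, but it covers all rectifiable arcs and trees.

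The estimates behind these results also give a bound that requires no geometric assumption. Recall that $K$ is \emph{regular} if $g$ is continuous. We put $\PW(K)\coloneqq\sum g(c)$, where $c$ runs over the critical points of $g$ in $\Omega$, counted with multiplicity.

\begin{thm}\label{thm:bound}
There is an absolute constant $C$ such that every regular compact set $K\subset\bC$ satisfies
\[
\calW_n(K)\le C\,e^{3\PW(K)},\qquad n\ge1 .
\]
In particular, $\calW_n(K)\le C$ for every continuum $K$ and every $n$.
\end{thm}

Whether $\PW(K)<\infty$ implies bounded Widom factors in the plane was asked in \cite{CSZ1} and discussed in \cite[Section 5]{CSZ4}. The case of finitely many components is posed as an open problem in \cite[Section 3]{CSZrev}. Theorem~\ref{thm:bound} settles both questions. (Finitely many isolated points are harmless, since one can place a zero at each.) We do not claim that this bound is sharp. For real sets one has $\calW_n\le2e^{\PW}$ \cite{CSZ1}, and we do not know whether the exponent $3$ can be lowered to $1$ in the plane.

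From \cite{MDRW} we take the idea of using a weight that is small where the set is badly behaved and has geometric mean close to $1$. Two changes remove the need for smoothness. First, we replace the Cauchy kernel by its $m$th derivative, which amounts, by duality, to using derivatives of weighted Faber polynomials as trial polynomials. The kernel is then so well localized that it can be estimated by its absolute value, with a loss that disappears as $m\to\infty$. Second, the weight depends on $n$ and is built from a maximal function of $g$. For the lower bounds we rescale $T_n$ and study the entire functions that arise in the limit.

\section{Constructing asymptotically optimal weights}\label{sec:upper}
\noindent In this section we prove that flatness in measure implies \eqref{eq:limit}. From now on $K$ is regular. After scaling and filling in holes we may assume that $\capacity(K)=1$ and $K=\overline\bC\setminus\Omega$. We abbreviate $\calW_n=\calW_n(K)$. The letters $C$ and $c$ denote positive constants, which are absolute unless a subscript says otherwise.

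Let $\omega$ be the equilibrium measure of $K$. For $y>0$ let $\omega_y$ be the harmonic measure at $\infty$ of $\{g>y\}$, which is carried by $\Gamma_y\coloneqq\{g=y\}$. These are the Riesz measures of the subharmonic functions $g$ and $(g-y)^+$. We write $B(z,t)$ for a closed disk, and
\[
\delta(\zeta)\coloneqq\dist(\zeta,K),\qquad M(z,t)\coloneqq\max_{B(z,t)}g .
\]
Let $\overline M(z,t)$ be the mean of $g$ over $\partial B(z,t)$. Harnack's inequality and the Poisson formula give, for $\zeta\in\Omega$ and $z\in\bC$,
\begin{equation}\label{eq:harnack}
M\bigl(\zeta,\tfrac12\delta(\zeta)\bigr)\le3g(\zeta),\qquad
|\nabla g(\zeta)|\le\frac{2g(\zeta)}{\delta(\zeta)},\qquad
M(z,t)\le3\overline M(z,2t).
\end{equation}

Our weights are built from the following maximal function of Peetre type:
\begin{equation}\label{eq:b}
b(\zeta)\coloneqq\max_{t\ge\delta(\zeta)/4}\ \frac{M(\zeta,t)}{g(\zeta)}\Bigl(\frac{\delta(\zeta)}{4t}\Bigr)^{5/2}\ \ge1 .
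\end{equation}
The facts we need about it are listed in the next lemma, which is proved in Section~\ref{sec:growth}.

\begin{lem}\label{lem:key}
Let $K$ be regular and let $y>0$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For $\zeta_0\in\bC$, $r>0$ and $L\ge1$ we have $\omega_y\{\zeta\in B(\zeta_0,Lr):\delta(\zeta)\ge r\}\le CL^2y$.
\item For $\lambda>0$ we have $\omega_y\{b>\lambda\}\le C/\lambda$.
\item For $z\in K$ we have
\[
\int b(\zeta)^{-6/5}\Bigl(\frac{\delta(\zeta)}{|\zeta-z|}\Bigr)^{3}d\omega_y(\zeta)\le Cy .
\]
\end{enumerate}
\end{lem}

All of our upper bounds come from one inequality.

\begin{lem}\label{lem:dual}
Let $m,n\ge1$ and $y>0$, and let $v$ be a positive Borel function on $\Gamma_y$ with $\log v\in L^1(\omega_y)$. Then
\[
\binom{n+m}{m}\calW_n\le e^{(n+m+1)y}\exp\Bigl(-\int\log v\,d\omega_y\Bigr)\sup_{z\in K}\int\frac{v(\zeta)\,d\omega_y(\zeta)}{|\zeta-z|^{m+1}} .
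\]
\end{lem}

\begin{proof}
By the Hahn--Banach theorem there is a complex measure $\nu$ on $K$, of total variation $1$, which annihilates the polynomials of degree less than $n$ and satisfies $\int z^n\,d\nu=\calW_n$. Then
\[
f(\zeta)\coloneqq\int\frac{d\nu(z)}{(\zeta-z)^{m+1}}=\binom{n+m}{m}\frac{\calW_n+o(1)}{\zeta^{n+m+1}},\qquad\zeta\to\infty .
\]
The function $\log|f|+(n+m+1)g$ is therefore subharmonic in $\Omega$, including $\infty$, and so
\[
\log\Bigl(\binom{n+m}{m}\calW_n\Bigr)\le(n+m+1)y+\int\log|f|\,d\omega_y .
\]
By Jensen's inequality, $\int\log(v|f|)\,d\omega_y\le\log\int v|f|\,d\omega_y$. By Fubini's theorem, $\int v|f|\,d\omega_y$ does not exceed the supremum in the statement.
\end{proof}

From here until the end of Section~\ref{sec:rect}, $K$ is a continuum. Put $\Psi(\tau)\coloneqq\psi(e^\tau)$ for $\Re\tau>0$. The map $\theta\mapsto\Psi(y+i\theta)$ carries $d\theta/2\pi$ to $\omega_y$, and we use it to identify $\bT$ with $\Gamma_y$. We write $|E|$ for the normalized measure of $E\subset\bT$. At $\zeta=\Psi(y+i\theta)$ we have $\rho(\zeta)=y\Psi'(y+i\theta)$, and we let $d(\zeta)\coloneqq|\rho(\zeta)|=g(\zeta)/|\nabla g(\zeta)|$. By Koebe's one-quarter theorem and \eqref{eq:harnack},
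\begin{equation}\label{eq:koebe}
\tfrac14d(\zeta)\le\delta(\zeta)\le2d(\zeta)\qquad\text{if }0<g(\zeta)\le1 .
\end{equation}
For $0<y\le1$, $\zeta=\Psi(y+i\theta)$ and $z\in K$ define
\[
\kappa_y(\theta,z)\coloneqq\frac{d(\zeta)}{|\zeta-z|}\le4,
\qquad\text{and let}\qquad
I_m\coloneqq\frac1{2\pi}\int_\bR\frac{dx}{(1+x^2)^{(m+1)/2}} .
\]
The next lemma allows us to ignore a small set of $\theta$, as well as the points far from $z$.

\begin{lem}\label{lem:criterion}
Let $q\colon\bT\to(0,1]$ be a Borel function with $\log q$ integrable. Suppose that for every $\epsilon>0$ there are Borel sets $E_y\subset\bT$, with $|\bT\setminus E_y|\le\epsilon$ for all small $y$, such that for every $m\ge2$
\begin{equation}\label{eq:near}
\limsup_{y\to0+}\ \sup_{z\in K}\ \frac1y\int_{S_y(z)}q(\theta)\,\kappa_y(\theta,z)^{m+1}\dth\le I_m,
\end{equation}
where $S_y(z)\coloneqq\{\theta\in E_y:\kappa_y(\theta,z)\ge1/2\}$. Then
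\[
\limsup_{n\to\infty}\calW_n\le\exp\Bigl(-\int_\bT\log q\,\dth\Bigr).
\]
\end{lem}

\begin{proof}
Fix $m\ge2$, take $\epsilon=m^{-2}$, and let $y=m/n$ with $n$ large. Define
\[
a\coloneqq\begin{cases}q&\text{on }G\coloneqq E_y\cap\{b\le m^2\},\\
8^{-m}b^{-6/5}q&\text{on }\bT\setminus G.\end{cases}
\]
We apply Lemma~\ref{lem:dual} with $v=a\,d^{m+1}$. The function $\log|\psi'|$ is harmonic and vanishes at $\infty$, so $\int\log d\,d\omega_y=\log y+y$. Since $\binom{n+m}{m}\ge n^m/m!$, we obtain
\begin{equation}\label{eq:basic}
\calW_n\le\frac{e^mm!}{m^m}\exp\Bigl(-\int_\bT\log a\,\dth\Bigr)\sup_{z\in K}\frac1y\int_\bT a(\theta)\,\kappa_y(\theta,z)^{m+1}\dth .
\end{equation}

By Lemma~\ref{lem:key}(ii), $|\bT\setminus G|\le Cm^{-2}$ and $\int(\log b)^2d\omega_y\le C$. The Cauchy--Schwarz inequality then gives
\[
\int_\bT\log\frac qa\,\dth=\int_{\bT\setminus G}\bigl(m\log8+\tfrac65\log b\bigr)\dth\le\frac Cm .
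\]
Write $\kappa=\kappa_y(\cdot,z)$. On $\bT\setminus G$ we use $\kappa\le4$, and on $G\setminus S_y(z)$ we use $\kappa<1/2$ and $b\le m^2$. On both sets we find
\[
a\,\kappa^{m+1}\le4m^{12/5}2^{-m}\,b^{-6/5}\kappa^3 .
\]
By \eqref{eq:koebe} and Lemma~\ref{lem:key}(iii), these two sets contribute at most $Cm^{12/5}2^{-m}$ to the supremum in \eqref{eq:basic}. The remaining set $G\cap S_y(z)$ is controlled by \eqref{eq:near}. Hence
\[
\limsup_{n\to\infty}\calW_n\le e^{C/m}\,\frac{e^mm!}{m^m}\bigl(I_m+Cm^{12/5}2^{-m}\bigr)\exp\Bigl(-\int_\bT\log q\,\dth\Bigr).
\]
As $m\to\infty$ we have $e^mm!/m^m\sim\sqrt{2\pi m}$ and $I_m\sim1/\sqrt{2\pi m}$, and the lemma follows.
\end{proof}

To verify \eqref{eq:near} we compare with a half-plane. Given $y_k\to0+$ and $\theta_k\in\bT$, put $\zeta_k=\Psi(y_k+i\theta_k)$ and
\begin{equation}\label{eq:chi}
\chi_k(\sigma)\coloneqq\frac{\Psi(y_k+i\theta_k+y_k\sigma)-\zeta_k}{\rho(\zeta_k)},\qquad\Re\sigma>-1 .
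\end{equation}

\begin{lem}\label{lem:model}
If $\chi_k(\sigma)\to\sigma$ locally uniformly, then for all $R>0$ and $z_k\in K$,
\[
\limsup_{k\to\infty}\frac1{y_k}\int_{|\theta-\theta_k|\le Ry_k}\kappa_{y_k}(\theta,z_k)^{m+1}\dth\le I_m .
\]
\end{lem}

\begin{proof}
With $\xi_k=(z_k-\zeta_k)/\rho(\zeta_k)$, the quantity in question equals
\[
\frac1{2\pi}\int_{-R}^R\Bigl|\frac{\chi_k'(ix)}{\chi_k(ix)-\xi_k}\Bigr|^{m+1}dx .
\]
We may assume that $\xi_k\to\xi\in\overline\bC$. If $\xi=\infty$, the limit is $0$. Otherwise $\Re\xi\le-1$ by Hurwitz's theorem, since $\chi_k$ omits $\xi_k$. The limit is then $\frac1{2\pi}\int_{-R}^R|ix-\xi|^{-m-1}dx\le I_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, sufficiency]
Let $K$ be flat in measure. Choose $\epsilon(y)\to0$ so slowly that the sets $E_y\coloneqq\{\theta:\beta_6(\Psi(y+i\theta))\le\epsilon(y)\}$ satisfy $|E_y|\to1$. By Lemma~\ref{lem:criterion} and Szeg\H{o}'s inequality, it is enough to check \eqref{eq:near} with $q\equiv1$.

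Let $y_k\to0+$ and $z_k\in K$, and suppose that $S_k\coloneqq S_{y_k}(z_k)$ is not empty. Pick $\theta_k\in S_k$ so that $d(\zeta_k)$ is at least half the supremum of $d$ over $S_k$. The functions $\chi_k$ are normalized and univalent on strips exhausting $\{\Re\sigma>-1\}$, so they form a normal family. On $|\xi|<1/4$ the inverse of $\chi_k$ vanishes at $0$ and has real part $g_{\zeta_k}(\xi)-1$, which tends to $\Re\xi$. It follows that $\chi_k(\sigma)\to\sigma$ locally uniformly.

Now let $\theta\in S_k$ and write $\Psi(y_k+i\theta)=\zeta_k+\xi\rho(\zeta_k)$. This point is within $4d(\zeta_k)$ of $z_k$, and $z_k$ is within $2d(\zeta_k)$ of $\zeta_k$. Thus $|\xi|\le6$. Since $g_{\zeta_k}(\xi)=1$, we also have $|\Re\xi|\le\epsilon(y_k)$. For large $k$, every such $\xi$ is the image under $\chi_k$ of a point with $|\Re\sigma|<1/2$ and $|\Im\sigma|<7$. As $\psi$ is injective, $|\theta-\theta_k|\le7y_k$ modulo $2\pi$. Lemma~\ref{lem:model} now gives \eqref{eq:near}.
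\end{proof}

\begin{rem}\label{rem:ac}
A Jordan curve is asymptotically conformal if $\psi$ has a quasiconformal extension whose complex dilatation tends to $0$ as $|w|\to1$; see \cite[Chapter 11]{pom}. For any choice of $y_k\to0+$ and $\theta_k$, the extended maps \eqref{eq:chi} then converge to the identity locally uniformly in $\bC$. Since $g_{\zeta_k}(\chi_k(\sigma))=(1+\Re\sigma)^+$, such a curve is flat in measure.
\end{rem}

\section{Rescaling asymptotically minimal polynomials}\label{sec:necessity}
\noindent We turn to the converse. In this section and the next we use the functions
\[
h_n(\tau)\coloneqq e^{-n\tau}T_n(\Psi(\tau)),\qquad\Re\tau>0 .
\]
They are power series in $e^{-\tau}$ with constant term $1$. The Bernstein--Walsh inequality $|T_n|\le\calW_ne^{ng}$ shows that $|h_n|\le\calW_n$.

\begin{proof}[Proof of Theorem~\ref{thm:main}, necessity]
Assume that $\calW_n\to1$. For $0<y<1$ let $N=\lceil1/y\rceil$, and define a function $e_y$ on $\Omega$ by
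\[
e_y(\Psi(\tau))\coloneqq|h_N(\tau)-1|+\frac1N\sum_{n=1}^N|h_n(\tau)-1| .
\]
By Parseval's identity, the mean of $|h_n-1|^2$ over any vertical line is at most $\calW_n^2-1$. Hence there is $\eta(y)$, tending to $0$ with $y$, such that $\int e_y\,d\omega_s\le\eta(y)$ for all $s>0$.

\smallskip\noindent\emph{Step 1: $e_y$ is small near most points of $\Gamma_y$.}
For $\zeta\in\Gamma_y$ and $L\ge1$, let $D_L(\zeta)$ be the set of $\xi$ with $|\xi|\le L$ for which $\zeta'=\zeta+\xi\rho(\zeta)$ satisfies $g(\zeta')\ge y/L$ and $\delta(\zeta')\ge d(\zeta)/L$. With $dA$ denoting area measure, put
\[
X_L(\zeta)\coloneqq\int_{D_L(\zeta)}e_y(\zeta+\xi\rho(\zeta))\,dA(\xi).
\]
Fix $L$ and let $y$ be small. For $\zeta$ and $\zeta'$ as above, \eqref{eq:koebe} shows that $\delta(\zeta)$, $d(\zeta)$, $\delta(\zeta')$ and $d(\zeta')$ are all comparable, with constants depending on $L$. By Lemma~\ref{lem:key}(i), the points $\zeta$ associated with a given $\zeta'$ therefore form a set of $\omega_y$-measure at most $C_Ly$. If $\zeta'=\Psi(s+i\theta)$, then $dA(\zeta')/d(\zeta')^2=ds\,d\theta/s^2$. Fubini's theorem gives
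\begin{equation}\label{eq:transport}
\int X_L\,d\omega_y\le C_Ly\int_{\{g\ge y/L\}}e_y(\zeta')\frac{dA(\zeta')}{d(\zeta')^2}\le C_Ly\,\eta(y)\int_{y/L}^\infty\frac{ds}{s^2}\le C_L\eta(y).
\end{equation}

\smallskip\noindent\emph{Step 2: passing to a limit.}
Suppose that $K$ is not flat in measure. Then there are $R,\epsilon>0$ and $y_k\to0+$ with $\omega_{y_k}\{\beta_R>\epsilon\}\ge\epsilon$. By Lemma~\ref{lem:key}(ii) and \eqref{eq:transport}, we can find $\lambda<\infty$, numbers $L_k\to\infty$ and points $\zeta_k\in\Gamma_{y_k}$ such that
\[
\beta_R(\zeta_k)>\epsilon,\qquad b(\zeta_k)\le\lambda,\qquad X_{L_k}(\zeta_k)\to0 .
\]
Write $u_k=g_{\zeta_k}$ and $z_k(\xi)=\zeta_k+\xi\rho(\zeta_k)$. We shall reach a contradiction by showing that a subsequence of $u_k$ tends locally uniformly to $(1+\Re\xi)^+$.

By \eqref{eq:b} and \eqref{eq:koebe}, $u_k(\xi)\le\lambda(1+16|\xi|)^{5/2}$. The zero set $K_k$ of $u_k$ is a continuum that meets $B(0,2)$, and its diameter tends to infinity. By Beurling's projection estimate \cite[Section III.9]{GM}, on each compact set $u_k$ is bounded by a constant times $\dist(\cdot,K_k)^{1/2}$. Together with the gradient bound in \eqref{eq:harnack}, this makes the $u_k$ locally equicontinuous. Passing to a subsequence, we have $u_k\to u$ locally uniformly. The open set $U\coloneqq\{u>0\}$ contains $0$, but at this stage it might be disconnected. Each compact subset of $U$ lies in $D_{L_k}(\zeta_k)$ for large $k$, so
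\begin{equation}\label{eq:L1}
e_{y_k}\circ z_k\to0\quad\text{in }L^1_{\mathrm{loc}}(U).
\end{equation}

Let $N=\lceil1/y_k\rceil$ and $w_k=\phi(\zeta_k)$, and consider the polynomials
\[
P_k\coloneqq w_k^{-N}\,T_N\circ z_k,\qquad Q_k\coloneqq\frac1N\sum_{n=1}^Nw_k^{-n}\,T_n\circ z_k .
\]
By the Bernstein--Walsh inequality they are locally bounded in $\bC$, and $|P_k|\le\calW_Ne^{Ny_k(u_k-1)}$. We may thus assume that they converge locally uniformly to entire functions $P$ and $Q$, with $|P|\le e^{u-1}$.

Off $K_k$ define $q_k\coloneqq(\phi\circ z_k)/w_k$. The functions $|q_k|^n=e^{ny_k(u_k-1)}$, $n\le N$, are locally uniformly bounded. For holomorphic functions, convergence in $L^1_{\mathrm{loc}}$ is locally uniform, so \eqref{eq:L1} yields
\begin{equation}\label{eq:PQ}
q_k^N\to P,\qquad\frac1N\sum_{n=1}^Nq_k^n\to Q\qquad\text{locally uniformly in }U .
\end{equation}
In particular $Q(0)=1$, and $|P|=e^{u-1}$ on $U$.

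\smallskip\noindent\emph{Step 3: identifying the limit.}
The function $\ell_k\coloneqq N(1-1/q_k)$ is injective on $\bC\setminus K_k$ and satisfies
\[
\ell_k\cdot\frac1N\sum_{n=1}^Nq_k^n=q_k^N-1,\qquad q_k^N=\Bigl(1-\frac{\ell_k}N\Bigr)^{-N}.
\]
Let $\ell\coloneqq(P-1)/Q$, a meromorphic function in $\bC$. By \eqref{eq:PQ}, on $U\setminus\{Q=0\}$ we have $\ell_k\to\ell$ and $P=e^\ell$. The last identity extends to the complement of the poles of $\ell$. Since $P$ is entire, there are no poles. Thus $\ell$ is entire, and by the maximum principle $\ell_k\to\ell$ locally uniformly in all of $U$. Moreover $\ell(0)=0$ and $\ell'(0)=\lim Ny_k=1$. By Hurwitz's theorem, $\ell$ is injective on $U$.

We have $1+\Re\ell\le u$ in $\bC$, with equality on $U$. Hence $u=(1+\Re\ell)^+$ and $U=\{\Re\ell>-1\}$. It follows that $\ell$ takes each value in a half-plane at most once. By Picard's theorem $\ell$ is a polynomial, and its degree must be $1$. Therefore $\ell(\xi)=\xi$ and $u(\xi)=(1+\Re\xi)^+$, which contradicts $\beta_R(\zeta_k)>\epsilon$.
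\end{proof}

\section{Continua with rectifiable harmonic measure}\label{sec:rect}
\noindent Here we prove Theorem~\ref{thm:rect}. For $\theta\in\calA$ we denote the angular limits by $\Psi(i\theta)$ and $\Psi'(i\theta)$, and for $z\in K$ we put $\calA_z\coloneqq\{\theta\in\calA:\Psi(i\theta)=z\}$. If $\theta\in\calA_z$, then $\Psi(i\theta+\sigma)=z+(1+o(1))\sigma\Psi'(i\theta)$ as $\sigma\to0$ non-tangentially. The images of small Stolz angles at $i\theta$ therefore contain truncated sectors at $z$, bisected by the direction $\Psi'(i\theta)$, of any opening less than $\pi$. In these sectors
\begin{equation}\label{eq:sector}
g(z+\xi)=(1+o(1))\Re\frac{\xi}{\Psi'(i\theta)},\qquad\xi\to0 .
\end{equation}
Sectors belonging to different $\theta$ are disjoint near $z$. So $\calA_z$ has at most two points, and if it has two, the two directions are opposite. By definition, $\sum_{\theta\in\calA_z}p(\theta)=1$ whenever $\calA_z$ is not empty.

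The set $\calA$ is a countable union of sets on which $\theta\mapsto\Psi(i\theta)$ is Lipschitz, with derivative $i\Psi'(i\theta)$. If $|\calA|=1$, the area formula shows that $\omega$ has density $\frac1{2\pi}\sum_{\theta\in\calA_z}|\Psi'(i\theta)|^{-1}$ with respect to length, and that
\begin{equation}\label{eq:area}
\int_\bT F(\theta)\,\dth=\int_K\sum_{\theta\in\calA_z}p(\theta)F(\theta)\,d\omega(z)
\end{equation}
for Borel functions $F\ge0$. In particular $\int p^{-1}\,d\theta/2\pi\le2$. Hence $\log p$ is integrable, and $1\le\Lambda\le2$ by Jensen's inequality.

For the lower bound we use an inequality of Duffin and Schaeffer \cite{DS}; see also \cite[Section 6.2]{boas}. It says that if $F$ is entire of exponential type at most $\alpha$, real on $\bR$ and bounded there by $W$, then $|F(\xi)|\le W\cosh(\alpha\Im\xi)$. For $F$ not necessarily real on $\bR$, we apply this to $\frac12\bigl(\gamma F(\xi)+\overline{\gamma F(\bar\xi)}\bigr)$ with a suitable unimodular $\gamma$, and get
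\begin{equation}\label{eq:DS}
|F(it)|+|F(-it)|\le2W\cosh(\alpha t),\qquad t>0 .
\end{equation}

\begin{lem}\label{lem:twosided}
Let $\calA_z=\{\theta_1,\theta_2\}$ with $\theta_1\ne\theta_2$, let $a_j=1/|\Psi'(i\theta_j)|$, and let $t>0$. Along any subsequence on which $\calW_n\to W<\infty$,
\[
\limsup_{n}\sum_{j=1}^2\Bigl|h_n\Bigl(\frac{ta_j}n+i\theta_j\Bigr)\Bigr|\le W\bigl(1+e^{-(a_1+a_2)t}\bigr).
\]
\end{lem}

\begin{proof}
We first show that $M(z,r)=O(r)$ as $r\to0$. By \eqref{eq:sector}, for small $r$ we have $g\le C_zr$ on $\partial B(z,r)$, except on two arcs which together make up $1/12$ of the circle. The last inequality in \eqref{eq:harnack} gives $M(z,r)\le6C_zr+M(z,2r)/4$, that is,
\[
\frac{M(z,r)}r\le6C_z+\frac12\cdot\frac{M(z,2r)}{2r}.
\]
The claim follows by iteration.

Let $\nu=a_1\Psi'(i\theta_1)=-a_2\Psi'(i\theta_2)$ and $F_n(\xi)\coloneqq T_n(z-i\nu\xi/n)$. By the claim and the Bernstein--Walsh inequality, the $F_n$ form a normal family in $\bC$. By \eqref{eq:sector}, any limit $F$ satisfies $|F(\xi)|\le We^{a_1\Im\xi}$ in the upper half-plane and $|F(\xi)|\le We^{-a_2\Im\xi}$ in the lower half-plane. Applying \eqref{eq:DS} to $e^{i(a_1-a_2)\xi/2}F(\xi)$ with $\alpha=(a_1+a_2)/2$, we find
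\[
e^{-a_1t}|F(it)|+e^{-a_2t}|F(-it)|\le W\bigl(1+e^{-(a_1+a_2)t}\bigr).
\]
Finally, $\Psi(ta_j/n+i\theta_j)=z\pm t\nu/n+o(1/n)$, with the plus sign for $j=1$. So along a subsequence on which $F_n\to F$, the sum in the lemma tends to the left-hand side above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
\emph{Upper bound.} We apply Lemma~\ref{lem:criterion} with $q=p$. Given $\epsilon>0$, the theorems of Lusin and Egorov provide a compact set $E\subset\calA$ with $|\bT\setminus E|\le\epsilon$ and the following properties. The functions $p(\theta)$, $\Psi(i\theta)$ and $\Psi'(i\theta)$ are continuous on $E$, and $\Psi'(i\theta+\sigma)\to\Psi'(i\theta)$ uniformly for $\theta\in E$ as $\sigma\to0$ in any fixed Stolz angle. We take $E_y=E$.

To check \eqref{eq:near}, let $y_k\to0+$ and $z_k\to z$ in $K$, and put $S_k=S_{y_k}(z_k)$. Then
\begin{equation}\label{eq:close}
|\Psi(i\theta)-z_k|\le C_Ey_k,\qquad\theta\in S_k .
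\end{equation}
Thus the sets $S_k$ accumulate only at points of $\calA_z\cap E$. For large $k$ we can split $S_k$ into at most two pieces $S_k(\theta^*)$, indexed by $\theta^*\in\calA_z\cap E$, each of which shrinks to $\theta^*$. For $\theta,\theta'\in S_k(\theta^*)$, integrate $\Psi'$ along the two segments joining $i\theta$ and $i\theta'$ to $\frac12|\theta-\theta'|+\frac i2(\theta+\theta')$. For large $k$ this gives
\[
|\Psi(i\theta)-\Psi(i\theta')|\ge\tfrac12|\Psi'(i\theta^*)|\,|\theta-\theta'| .
\]
By \eqref{eq:close}, $S_k(\theta^*)$ has diameter $O(y_k)$. For any choice of $\theta_k\in E$, the maps \eqref{eq:chi} tend to the identity. So by Lemma~\ref{lem:model}, the piece $S_k(\theta^*)$ contributes at most $p(\theta^*)I_m+o(1)$ to \eqref{eq:near}. Summing over $\theta^*$ proves \eqref{eq:near}, and hence $\limsup\calW_n\le\Lambda$.

\smallskip\noindent\emph{Lower bound.} Consider any subsequence along which $\calW_n\to W$ and $h_n\to h$ locally uniformly. Then $W\le\Lambda$, and $h$ is a bounded power series in $e^{-\tau}$ with constant term $1$. We claim that for every Borel function $s\colon\bT\to(0,\infty)$,
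\begin{equation}\label{eq:weak}
h_n\bigl(s(\theta)/n+i\theta\bigr)\to h(i\theta)\qquad\text{weak-$*$ in }L^\infty(\bT).
\end{equation}
For constant $s$ this holds because the Fourier coefficients converge. It follows for $s$ with countably many values. By Cauchy's estimate $|h_n'(\tau)|\le\calW_n/\Re\tau$, replacing $s$ by $\tilde s$ changes the left-hand side by at most $\calW_n|\log(s/\tilde s)|$. The general case therefore follows by approximation.

Fix $t>0$, and let $H_n(\theta)$ be the left-hand side of \eqref{eq:weak} with $s(\theta)=t/|\Psi'(i\theta)|$ on $\calA$. Since $1/p$ is integrable, \eqref{eq:weak} and \eqref{eq:area} give
\[
\int_\bT\frac{|h(i\theta)|}{p(\theta)}\dth\le\liminf_n\int_\bT\frac{|H_n|}{p}\dth=\liminf_n\int_K\sum_{\theta\in\calA_z}|H_n(\theta)|\,d\omega(z).
\]
The last integrand is at most $2\calW_n$. Its upper limit is at most $W$ if $\calA_z$ is a single point, and otherwise it is bounded by Lemma~\ref{lem:twosided}. We apply Fatou's lemma and then let $t\to\infty$, which gives
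\[
\int_\bT\frac{|h(i\theta)|}{p(\theta)}\dth\le W .
\]
We can now finish as in the solution of the limiting extremal problem in \cite[Section 3]{BERW}. Jensen's inequality and the subharmonicity of $\log|h|$ yield
\[
\log\Lambda\ge\log W\ge\log\int_\bT\frac{|h|}{p}\dth\ge\int_\bT\log|h|\,\dth+\log\Lambda\ge\log\Lambda .
\]
Equality holds throughout. Thus $W=\Lambda$, $|h|=\Lambda p$ almost everywhere, and $h$ is outer. These properties determine $W$ and $h$, so the full sequences converge.
\end{proof}

\section{Growth of the Green function near a level curve}\label{sec:growth}
\noindent It remains to prove Lemma~\ref{lem:key} and Theorem~\ref{thm:bound}. In this section $K$ is any regular compact set, normalized as in Section~\ref{sec:upper}. Jensen's formula reads $\overline M(z,T)-\overline M(z,t)=\int_t^T\omega(B(z,s))\,ds/s$, and the analogous formula holds for $(g-y)^+$ and $\omega_y$. In particular, for $\mu=\omega$ and for $\mu=\omega_y$,
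\begin{equation}\label{eq:jensen}
\mu(B(z,t))\log(T/t)\le M(z,T),\qquad0<t\le T .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
(i) The part of $\Gamma_y$ in question can be covered by $CL^2$ disks $B(\zeta,r/8)$ with $\zeta\in\Gamma_y$ and $\delta(\zeta)\ge r$. By \eqref{eq:jensen} and \eqref{eq:harnack}, each of them has $\omega_y$-measure at most $M(\zeta,er/8)\le3y$.

\smallskip(ii) We may assume that $\lambda\ge3$. For $\zeta\in\Gamma_y$ with $b(\zeta)>\lambda$, choose a radius $t=t(\zeta)$ at which the maximum in \eqref{eq:b} is attained, and put $Y=Y(\zeta)\coloneqq M(\zeta,t)$. By \eqref{eq:harnack} we have $t>\delta(\zeta)/2$. Maximality then gives
\begin{equation}\label{eq:doubling}
M(\zeta,Lt)\le L^{5/2}Y,\qquad L\ge1/2 .
\end{equation}
Thus $\overline M(\zeta,t/2)\le2^{-5/2}Y$, whereas $\overline M(\zeta,2t)\ge Y/3$ by \eqref{eq:harnack}. Jensen's formula shows that
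\begin{equation}\label{eq:mass}
\omega(B(\zeta,2t))\ge\frac{1/3-2^{-5/2}}{\log4}\,Y\ge\frac Y{10}.
\end{equation}
In particular $Y\le10$, so the radii $t(\zeta)$ are bounded.

Note that $Y=y\,b(\zeta)(4t/\delta(\zeta))^{5/2}>\lambda y$. For $k\ge0$, let $Z_k$ be the set of those $\zeta$ for which $2^k\lambda y\le Y(\zeta)<2^{k+1}\lambda y$. On $Z_k$ we have $(4t/\delta)^{5/2}<2^{k+1}$, and hence
\begin{equation}\label{eq:deltalow}
\delta(\zeta)\ge2^{-2k/5}\,t(\zeta).
\end{equation}
By Vitali's covering lemma there are points $\zeta_j\in Z_k$, with radii $t_j=t(\zeta_j)$, such that the disks $B(\zeta_j,2t_j)$ are disjoint and each $B(\zeta,2t(\zeta))$, $\zeta\in Z_k$, meets one of them for which $t(\zeta)\le2t_j$. We assign $\zeta$ to such an index $j$, so that $|\zeta-\zeta_j|\le6t_j$. By \eqref{eq:mass} there are at most $10/(2^k\lambda y)$ indices.

If $\zeta$ is assigned to $j$, then $t(\zeta)$ cannot be much smaller than $t_j$. Indeed, by \eqref{eq:mass}, \eqref{eq:jensen} and \eqref{eq:doubling},
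\[
\frac{Y(\zeta)}{10}\log\frac{4t_j}{2t(\zeta)}\le M(\zeta,4t_j)\le M(\zeta_j,10t_j)\le10^{5/2}Y(\zeta_j)\le2\cdot10^{5/2}Y(\zeta).
\]
Hence $t(\zeta)\ge ct_j$, and \eqref{eq:deltalow} gives $\delta(\zeta)\ge c\,2^{-2k/5}t_j$. By part (i), the points assigned to $j$ lie in a set of $\omega_y$-measure at most $C2^{4k/5}y$. Summing over $j$ and $k$, we obtain
\[
\omega_y\{b>\lambda\}\le\sum_{k\ge0}\frac{10}{2^k\lambda y}\,C2^{4k/5}y\le\frac C\lambda .
\]

\smallskip(iii) Fix $z\in K$ and let $V(t)\coloneqq\omega_y(B(z,t))$. Let $\zeta\in\Gamma_y$ and $t=|\zeta-z|$, so that $t\ge\delta(\zeta)$. By \eqref{eq:jensen}, $V(t)\le M(z,et)\le M(\zeta,4t)$. Consequently
\[
y+V(t)\le2M(\zeta,4t)\le2y\,b(\zeta)\bigl(16t/\delta(\zeta)\bigr)^{5/2}.
\]
Raising this to the power $6/5$, we see that the integrand in (iii) is at most $C(1+V(|\zeta-z|)/y)^{-6/5}$. The set $\{\zeta:V(|\zeta-z|)\le s\}$ has $\omega_y$-measure at most $s$. The integral is therefore bounded by $C\int_0^\infty(1+s/y)^{-6/5}ds=5Cy$.
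\end{proof}

The critical points of $g$ enter only through the following estimate.

\begin{lem}\label{lem:entropy}
For $0<y\le1$ we have $\int\log(y/\delta)\,d\omega_y\le\log8+\PW(K)$.
\end{lem}

\begin{proof}
Let $J$ be the number of critical points with $g>y/2$, counted with multiplicity. It is finite because $K$ is regular. The analytic function $2\partial g$ has modulus $|\nabla g|$ and behaves like $1/z$ at $\infty$. The Poisson--Jensen formula in $\{g>y\}$ therefore gives
\begin{equation}\label{eq:PJ}
\int\log|\nabla g|\,d\omega_y=\sum_c\bigl(g(c)-y\bigr)^+-y\le\PW(K)-\frac{Jy}2 .
\end{equation}

Next we use Green's lines. For $\theta\in\bT$, follow the gradient line of $g$ that comes from $\infty$ in the direction $\theta$, and let $Z(s+i\theta)$ be its point at level $g=s$. This point is defined for all $s>y/2$, unless the line runs into one of the $J$ critical points. A critical point of multiplicity $k$ stops at most $k+1\le2k$ lines, so the set $\Theta$ of exceptional directions has at most $2J$ elements.

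On $\{s>y/2,\ \theta\notin\Theta\}$ the map $Z$ is an inverse of $g+i\tilde g$, where $\tilde g$ is a harmonic conjugate of $g$. It is thus holomorphic and injective modulo $2\pi i$, it omits $K$, and $|Z'|=1/|\nabla g\circ Z|$. Since $d\omega_y=|\nabla g|\,|d\zeta|/2\pi$, the map $\theta\mapsto Z(y+i\theta)$ carries $d\theta/2\pi$ to $\omega_y$. We apply Koebe's one-quarter theorem in the disk about $y+i\theta$ of radius $r(\theta)\coloneqq\min\{y/2,\dist(\theta,\Theta)\}$. At the point $Z(y+i\theta)$ it gives $\delta\ge r(\theta)/(4|\nabla g|)$, that is,
\[
\log\frac y\delta\le\log8+\log|\nabla g|+\log\frac{y}{2r(\theta)} .
\]
The mean of the last term is at most $\frac{2J}{2\pi}\int_{-y/2}^{y/2}\log\frac y{2|\theta|}\,d\theta=Jy/\pi$. Adding this to \eqref{eq:PJ} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Apply Lemma~\ref{lem:dual} with $m=2$, $y=1/n$ and $v=b^{-6/5}\delta^3$. By Lemma~\ref{lem:key}(iii), the supremum there is at most $Cy$. By Lemma~\ref{lem:key}(ii), $\int\log b\,d\omega_y\le C$. Since $\binom{n+2}2\ge1/(2y^2)$, we conclude from Lemma~\ref{lem:entropy} that
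\[
\calW_n\le C\exp\Bigl(3\int\log\frac y\delta\,d\omega_y\Bigr)\le Ce^{3\PW(K)} .
\]
A continuum is regular and its Green function has no critical points, which gives the last assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{and16} V.~V. Andrievskii, \emph{Chebyshev polynomials on a system of continua}, Constr. Approx. \textbf{43} (2016), 217--229.

\bibitem{and17} V.~V. Andrievskii, \emph{On Chebyshev polynomials in the complex plane}, Acta Math. Hungar. \textbf{152} (2017), 505--524.

\bibitem{AN} V.~V. Andrievskii and F. Nazarov, \emph{On the Totik--Widom property for a quasidisk}, Constr. Approx. \textbf{50} (2019), 497--505.

\bibitem{boas} R.~P. Boas, \emph{Entire Functions}, Academic Press, New York, 1954.

\bibitem{BERW} B. Buchecker, B. Eichinger, O. Rubin and A. Wennman, \emph{Chebyshev polynomials on a Jordan arc}, arXiv:2608.13445.

\bibitem{CSZ1} J.~S. Christiansen, B. Simon and M. Zinchenko, \emph{Asymptotics of Chebyshev polynomials, I. Subsets of $\mathbb R$}, Invent. Math. \textbf{208} (2017), 217--245.

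\bibitem{CSZ4} J.~S. Christiansen, B. Simon and M. Zinchenko, \emph{Asymptotics of Chebyshev polynomials, IV. Comments on the complex case}, J. Anal. Math. \textbf{141} (2020), 207--223.

\bibitem{CSZrev} J.~S. Christiansen, B. Simon and M. Zinchenko, \emph{Widom factors and Szeg\H{o}--Widom asymptotics, a review}, arXiv:2112.06450.

\bibitem{DS} R.~J. Duffin and A.~C. Schaeffer, \emph{On some inequalities of S. Bernstein and W. Markoff for derivatives of polynomials}, Bull. Amer. Math. Soc. \textbf{44} (1938), 289--297.

\bibitem{faber} G. Faber, \emph{\"Uber Tschebyscheffsche Polynome}, J. Reine Angew. Math. \textbf{150} (1920), 79--106.

\bibitem{GM} J.~B. Garnett and D.~E. Marshall, \emph{Harmonic Measure}, Cambridge University Press, 2005.

\bibitem{KB} S.~O. Kamo and P.~A. Borodin, \emph{Chebyshev polynomials for Julia sets}, Moscow Univ. Math. Bull. \textbf{49} (1994), 44--45.

\bibitem{MDRW} E. Mi\~na-D\'iaz, O. Rubin and A. Wennman, \emph{Norms of Chebyshev and Faber polynomials on curves with corners and cusps}, arXiv:2509.22588.

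\bibitem{pom} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, Berlin, 1992.

\bibitem{suetin} P.~K. Suetin, \emph{Series of Faber Polynomials}, Gordon and Breach, Amsterdam, 1998.

\bibitem{szego} G. Szeg\H{o}, \emph{Bemerkungen zu einer Arbeit von Herrn M. Fekete}, Math. Z. \textbf{21} (1924), 203--208.

\bibitem{totik} V. Totik, \emph{Chebyshev polynomials on compact sets}, Potential Anal. \textbf{40} (2014), 511--524.

\bibitem{widom} H. Widom, \emph{Extremal polynomials associated with a system of curves in the complex plane}, Adv. Math. \textbf{3} (1969), 127--232.

\end{thebibliography}
\end{document}
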